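\documentclass[11pt,reqno]{amsart}

\usepackage{enumerate,amsmath,amssymb,amsthm}
\usepackage{geometry}

\theoremstyle{plain}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cT}{\mathcal{T}}
\DeclareMathOperator{\vol}{Vol}
\DeclareMathOperator{\sys}{sys}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\hull}{hull}
\DeclareMathOperator{\HC}{HC}
\DeclareMathOperator{\GL}{GL}
\numberwithin{equation}{section}

\title{Short noncontractible loops on connected sums.}
\author{Claude}
\date{Autonomous unpublished manuscript}

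\begin{document}

\begin{abstract}
We determine how the systolic volume of a connected sum grows with the number of summands, in every dimension.

First, we show that a connected sum of $k$ closed oriented aspherical $n$-manifolds has systolic volume at least $c_n\,k/(\log k)^2$. The same holds for rationally essential summands, and for essential summands whose fundamental groups have no element of order two. Conversely, for every closed oriented manifold $M$, the connected sum of $k$ copies of $M$ has systolic volume at most $C_M\,k/(\log k)^2$. Thus the asymptotic theorem of Gromov and Buser--Sarnak for surfaces of large genus holds in all dimensions, with an exponent that does not depend on the dimension. The previous bounds were $k\,e^{-C\sqrt{\log k}}$ from below and $k/\log k$ from above.

Second, we show that the Betti numbers of a closed oriented aspherical $n$-manifold of systolic volume $\sigma$ are at most $C_n\,\sigma(\log(2+\sigma))^n$. This improves a bound of Gromov and is optimal in even dimensions.
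\end{abstract}

\maketitle

\section{Introduction}\label{section.introduction}

The systole $\sys(M,h)$ of a closed Riemannian $n$-manifold is the least length of a noncontractible loop. The \emph{systolic volume} of $M$ is
$$\sigma(M)=\inf_h\frac{\vol(M,h)}{\sys(M,h)^n},$$
where $h$ runs over all Riemannian metrics. Manifolds in this paper are connected and oriented. Such a manifold is \emph{essential} if the image $a_M\in H_n(\pi_1(M);\Z)$ of its fundamental class is nonzero. Aspherical manifolds are essential. Gromov \cite{G1} proved that essential manifolds have positive systolic volume.

For surfaces, the order of growth of $\sigma$ is known. The lower bound below is due to Gromov and the upper bound to P.~Buser and P.~Sarnak.

\begin{theorem}[\cite{G1}, \cite{BS}]\label{thm.surfaces}
There are positive constants $c$ and $C$ such that the closed orientable surface $\Sigma_g$ of genus $g\geq 2$ satisfies
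$$c\,\frac{g}{(\log g)^2}\leq\sigma(\Sigma_g)\leq C\,\frac{g}{(\log g)^2}.$$
\end{theorem}

\noindent In other words, a surface of genus $g$ and area $g$ has a noncontractible loop of length $O(\log g)$, and no better bound holds. This estimate has been refined in several ways. F.~Balacheff, H.~Parlier and S.~Sabourau \cite{BPS} obtained it for many homologically independent loops. S.~Karam \cite{Ka} obtained it for about $\log g$ homotopically independent loops with a common base point. These works rely on the topology of curves and graphs in a surface.

\medskip

The surface $\Sigma_g$ is the connected sum of $g$ tori. So the counterpart of Theorem~\ref{thm.surfaces} in higher dimensions is the following question: how does $\sigma(\#_kM)$ grow with $k$, where $\#_kM$ is the connected sum of $k$ copies of $M$? As far as we know, the best answer so far is the following. The lower bound is due to S.~Sabourau, building on \cite[\S6.4]{G1}, and the upper bound to I.~Babenko and F.~Balacheff.

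\begin{theorem}[\cite{Sab}, \cite{BB}]\label{thm.previous}
Let $M$ be a closed essential manifold of dimension $n\geq3$. There are positive constants $c$, $C'$ and $C$ such that, for every $k\geq2$,
$$c\,\frac{k}{\exp(C'\sqrt{\log k})}\leq\sigma(\#_kM)\leq C\,\frac{k}{\log k}.$$
\end{theorem}

\noindent If $M$ has nonzero simplicial volume, then \cite[6.4.D$'$]{G1} gives the better lower bound $c\,k/(\log k)^n$. Together with Theorem~\ref{thm.surfaces}, this suggests that the right power of the logarithm is $n$. We show that it is $2$, under a mild condition on $2$-torsion.

\begin{definition}\label{def.admissible}
A class $a\in H_n(G;\Z)$ is \emph{admissible} if one of the following holds:
\begin{enumerate}
\item $a\neq0$ and the group $G$ has no element of order two;
\item no power of $2$ annihilates $a$.
\end{enumerate}
A closed manifold $M$ is admissible if $a_M$ is.
\end{definition}

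\noindent Aspherical manifolds, rationally essential manifolds and lens spaces whose order is not a power of $2$ are admissible.

\begin{maintheorem}\label{maintheorem1}
Let $n\geq3$ and $k\geq1$.
\begin{enumerate}
\item If $M_1,\ldots,M_k$ are closed admissible $n$-manifolds, then
$$\sigma(M_1\#\cdots\#M_k)\geq c_n\,\frac{k}{(\log(k+1))^2},$$
where $c_n>0$ depends only on $n$.
\item For every closed $n$-manifold $M$, there is a constant $C_M$, independent of $k$, such that
$$\sigma(\#_kM)\leq C_M\,\frac{k}{(\log(k+1))^2}.$$
\end{enumerate}
In particular, $\sigma(\#_kM)$ has the exact order $k/(\log k)^2$ for every admissible $M$.
\end{maintheorem}

Theorem~\ref{maintheorem1} improves both sides of Theorem~\ref{thm.previous}. The reason for the exponent $2$ is the following. A manifold of volume $V$ and unit systole can be cut into small cells so that the set where three cells meet has $(n-2)$-dimensional size $O(V(\log V)^2)$. A free product acts on a tree, and three points of a tree have a single center. Hence almost every point of this set serves at most one summand, whereas each summand needs a definite amount of it.

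\medskip

For manifolds that are not connected sums, the exponent $n$ does occur. Gromov \cite[6.4.C]{G1} bounded the Betti numbers of an aspherical manifold by $C\sigma\exp(C'\sqrt{\log\sigma})$. The cells used for Theorem~\ref{maintheorem1} give the following improvement.

\begin{maintheorem}\label{maintheorem2}
Let $n\geq2$. There are positive constants $C_n$ and $c_n$ such that the following holds.
\begin{enumerate}
\item If $M$ is a closed aspherical $n$-manifold and $\mathbb F$ is a field, then
$$\sum_j b_j(M;\mathbb F)\leq C_n\,\sigma(M)\,\big(\log(2+\sigma(M))\big)^n.$$
\item If $M_1,\ldots,M_k$ are closed essential $n$-manifolds, then
$$\sigma(M_1\#\cdots\#M_k)\geq c_n\,\frac{k}{(\log(k+1))^n}.$$
\end{enumerate}
\end{maintheorem}

\noindent The first bound is optimal for even $n$, see Section~\ref{section.consequences}. We do not obtain the exact order for essential manifolds that are not admissible, such as $\R P^3$. For them, our results place $\sigma(\#_kM)$ between constant multiples of $k/(\log k)^n$ and $k/(\log k)^2$.

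\medskip

Several ideas are borrowed. The cells are Voronoi cells with random exponential shifts, as introduced for graphs in \cite{MPX} and \cite{MPVX}. Random partitions were recently applied to simplicial volume and volumes of balls by H.~Zhang \cite{Zh}. Assigning a triangle to the center of a tripod is the idea behind T.~Delzant's additivity theorem for presentations of free products \cite{De}. The examples in Theorem~\ref{maintheorem1}\,(2) combine the reflection trick of M.~Davis \cite{Da}, congruence subgroups as in \cite{BS}, and the idea of \cite{BB} of arranging thin copies of $M$ in a pattern without short cycles.

\bigskip

Section~\ref{section.consequences} gives some consequences of the two theorems. Section~\ref{section.classes} collects the known results that we use. In Section~\ref{section.cells}, we construct the cells and prove Theorem~\ref{maintheorem2}. The two parts of Theorem~\ref{maintheorem1} are proved in Sections~\ref{section.lower} and~\ref{section.upper}.

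\section{Consequences for short loops}\label{section.consequences}

Normalizing the volume turns Theorem~\ref{maintheorem1} into the following form of the $\log g$ bound.

\begin{corollary}
Let $M$ be a closed admissible $n$-manifold, for instance the $n$-torus, with $n\geq3$. Let $k\geq2$. Every metric of volume $k$ on $\#_kM$ has a noncontractible loop of length at most $C_n(\log k)^{2/n}$. Some metric of volume $k$ has no such loop of length less than $c_M(\log k)^{2/n}$.
\end{corollary}

Next, let $M$ be a closed arithmetic hyperbolic $n$-manifold, and let $M_{(k)}$ be a principal congruence cover of degree $k$. Its systole is at least $c\log k$, see \cite[3.C.6]{G2}. Thus
\begin{equation}\label{eq.congruence}
\sigma(M_{(k)})\leq C\,\frac{k}{(\log k)^n}.
\end{equation}
For $n\geq3$, the manifolds $M_{(k)}$ and $\#_kM$ have the same simplicial volume. Yet, by Theorem~\ref{maintheorem1}, the systolic volume of the second exceeds that of the first by a factor of at least $c(\log k)^{n-2}$.

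For even $n$, the total Betti number of $M_{(k)}$ is at least $k|\chi(M)|$, and $\chi(M)\neq0$. So \eqref{eq.congruence} also shows that Theorem~\ref{maintheorem2}\,(1) is optimal up to the constant.

\section{Systolic volume of homology classes}\label{section.classes}

\begin{definition}
Let $G$ be a finitely presented group and $a\in H_n(G;\Z)$. A \emph{geometric cycle} representing $a$ is a compact oriented $n$-dimensional pseudomanifold $X$ with a piecewise smooth Riemannian metric and a map $f:X\to K(G,1)$ such that $f_*[X]=a$. We denote by $\sys_f(X)$ the least length of a loop whose image under $f$ is noncontractible. We set
$$\sigma(G,a)=\inf\frac{\vol(X)}{\sys_f(X)^n},$$
where the infimum runs over all geometric cycles representing $a$.
\end{definition}

It follows from the definition that
\begin{equation}\label{eq.monotone}
\sigma(G',\varphi_*a)\leq\sigma(G,a)
\end{equation}
for every homomorphism $\varphi:G\to G'$, and that $\sigma(M)\geq\sigma(\pi_1(M),a_M)$. We use three known theorems.

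\begin{theorem}[Babenko \cite{Ba}, Brunnbauer \cite{Br}]\label{thm.homological}
If $M$ is a closed oriented manifold of dimension at least $3$, then $\sigma(M)=\sigma(\pi_1(M),a_M)$.
\end{theorem}

\begin{theorem}[Gromov {\cite[6.4.A]{G1}}, see also \cite{Bu}]\label{thm.regular}
For every $n\geq2$, there is $A_n>0$ with the following property. For every nonzero $a\in H_n(G;\Z)$ and every $\varepsilon>0$, there is a geometric cycle $(X,f)$ representing $a$ such that $\sys_f(X)=1$, $\vol(X)\leq\sigma(G,a)+\varepsilon$, and
$$\vol B(x,R)\geq A_nR^n\qquad\text{for all }x\in X\text{ and }\varepsilon\leq R\leq\tfrac12.$$
\end{theorem}

\noindent In particular, $\sigma(G,a)\geq A_n2^{-n}$ when $a\neq0$.

The Hausdorff content $\HC_m(Z)$ of a compact metric space $Z$ is the infimum of $\sum r_j^m$ over all covers of $Z$ by balls of radii $r_j$.

\begin{theorem}[Liokumovich--Lishak--Nabutovsky--Rotman \cite{LLNR}, see also \cite{Pa}]\label{thm.width}
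For every integer $m\geq1$, there is $\varepsilon_m>0$ with the following property. If a compact metric space $Z$ satisfies $\HC_m(Z)<\varepsilon_mr^m$, then there is a continuous map from $Z$ to a simplicial complex of dimension at most $m-1$ whose fibers have diameter at most $r$.
\end{theorem}

\section{Random cells and Betti numbers}\label{section.cells}

In this section we cover a geometric cycle by small cells that rarely meet in large numbers, and we prove Theorem~\ref{maintheorem2}.

Let $a\in H_n(G;\Z)$ be nonzero, with $n\geq 2$. Put $r=\frac1{20}$. Fix a cycle $(X,f)$ given by Theorem~\ref{thm.regular} with $\varepsilon=\min\{r/2,\sigma(G,a)\}$. Its volume $V$ is at most $2\sigma(G,a)$. Let $\widetilde X\to X$ be the principal $G$-covering induced by $f$. It is trivial over every open ball of radius $\frac12$, since a loop in such a ball is homotopic to a product of loops of length less than $1$.

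Here and in Section~\ref{section.lower}, the letters $C$ and $c$ denote positive constants depending only on $n$.

The following lemma comes from \cite{MPX} and \cite{MPVX}.

\begin{lemma}\label{lemma.shifts}
Let $d_1,\ldots,d_N$ be real numbers, and let $\xi_1,\ldots,\xi_N$ be independent exponential random variables of rate $\kappa$. The probability that at least $j+1$ of the numbers $d_\alpha-\xi_\alpha$ lie within $t$ of their minimum is at most $(\kappa t)^j$.
\end{lemma}

\begin{proof}
We may assume $N>j$. Condition on the set $S$ of indices of the $j$ smallest numbers, and on the values of the other numbers. Let $v$ be the least of these values. The variables $\xi_\alpha$ with $\alpha\in S$ remain independent, and each is conditioned on $\xi_\alpha>d_\alpha-v$. An exponential variable has no memory. Hence $v-(d_\alpha-\xi_\alpha)\leq t$ holds with probability at most $1-e^{-\kappa t}\leq\kappa t$. The event in the statement requires this for all $\alpha\in S$.
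\end{proof}

\begin{proposition}\label{prop.cells}
There are finitely many open balls $B_\alpha$ of radius $\frac14$ in $X$, and a number $\kappa\leq C\log(2+V)$, such that for every sufficiently small $\delta>0$ one can find
\begin{itemize}
\item closed sets $C_\alpha\subset B_\alpha$, and a continuous partition of unity $(\chi_\alpha)$ with $\chi_\alpha=0$ outside $C_\alpha$,
\item a finite set $Y\subset X$ such that the balls $B(y,\delta)$, $y\in Y$, cover $X$,
\item a set of indices $A(y)$ for each $y\in Y$,
\end{itemize}
with the following properties.
\begin{enumerate}
\item If $C_\alpha$ meets $B(y,\delta)$, then $\alpha\in A(y)$. If $\alpha\in A(y)$, then $B(y,\delta)\subset B_\alpha$.
\item For $1\leq j\leq n+1$, the number $N_j$ of points $y\in Y$ with $|A(y)|\geq j+1$ satisfies
$$N_j\leq C\,V\kappa^j\delta^{j-n}.$$
\end{enumerate}
\end{proposition}

\begin{proof}
Let $x_1,\ldots,x_N$ be a maximal $r$-separated set, and put $B_\alpha=B(x_\alpha,\frac14)$. The open balls $B(x_\alpha,r/2)$ are disjoint, so $N\leq CV$ by Theorem~\ref{thm.regular}. Put $\kappa=r^{-1}\log(4N)$.

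The space $X$ is a finite union of Riemannian $n$-simplices. So, for $\delta$ small enough, we can choose $Y$ with $|Y|\leq CV\delta^{-n}$. We also require $\delta<\frac1{40}$.

Take independent exponential variables $\xi_\alpha$ of rate $\kappa$. Define the $1$-Lipschitz functions
$$\phi_\alpha(x)=\dist(x,x_\alpha)-\xi_\alpha,\qquad\phi=\min_\alpha\phi_\alpha,$$
and the sets
$$C_\alpha=\{\phi_\alpha\leq\phi+\delta\},\qquad A(y)=\{\alpha\mid\phi_\alpha(y)\leq\phi(y)+3\delta\}.$$
Let $\chi_\alpha$ be $\max\{\phi+\delta-\phi_\alpha,0\}$ divided by the sum of these functions over all indices.

By Lemma~\ref{lemma.shifts}, the expectation of $N_j$ is at most $|Y|(3\kappa\delta)^j$. The probability that some $\xi_\alpha$ exceeds $r$ is at most $Ne^{-\kappa r}=\frac14$. By Markov's inequality, there is an outcome in which every $\xi_\alpha$ is at most $r$, and every $N_j$ with $j\leq n+1$ is at most $2(n+1)$ times its expectation. This gives (2).

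If $x\in C_\alpha\cap B(y,\delta)$, then $\phi_\alpha(y)\leq\phi(x)+2\delta\leq\phi(y)+3\delta$, so $\alpha\in A(y)$. Finally, $\phi\leq r$ everywhere. So $\alpha\in A(y)$ implies $\dist(y,x_\alpha)\leq2r+3\delta$, and hence $B(y,\delta)\subset B_\alpha$. This proves (1), and also the inclusion $C_\alpha\subset B_\alpha$.
\end{proof}

We now describe the nerve of these cells. Choose a sheet $\widetilde B_\alpha$ of $\widetilde X$ over each ball $B_\alpha$, and let $\widetilde C_\alpha\subset\widetilde B_\alpha$ be the lift of $C_\alpha$. Let $\widetilde\cN$ be the nerve of the cover of $\widetilde X$ by the sets $g\widetilde C_\alpha$. Its vertices are pairs $(g,\alpha)$, and we call $g\in G$ the \emph{label} of the vertex. The vertices of a simplex have distinct indices $\alpha$, so $G$ acts freely on the set of simplices.

For $\tilde x\in\widetilde X$, let $s(\tilde x)$ be the simplex formed by all the pairs $(g,\alpha)$ with $\tilde x\in g\widetilde C_\alpha$. The partition of unity defines an equivariant map
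$$\nu:\widetilde X\to\widetilde\cN\qquad\text{with}\qquad\nu(\tilde x)\in s(\tilde x).$$

For each $y\in Y$, fix a lift $\tilde y$ and put
$$S(y)=\{(g,\alpha)\mid\alpha\in A(y),\ \tilde y\in g\widetilde B_\alpha\}.$$
This set has $|A(y)|$ elements. Proposition~\ref{prop.cells}\,(1) gives the following.
\begin{equation}\label{eq.witness}
\text{If $\tilde x$ lies over $B(y,\delta)$, then a translate of $s(\tilde x)$ is contained in $S(y)$.}
\end{equation}

\begin{theorem}\label{thm.complexity}
Let $a\in H_n(G;\Z)$ be nonzero and put $\sigma=\sigma(G,a)$. There are a $\Delta$-complex $P$, which is the union of at most $C\sigma(\log(2+\sigma))^n$ simplices of dimension $n$, a map $F:P\to K(G,1)$, and a class $z\in H_n(P;\Z)$ such that $F_*z=a$.
\end{theorem}

\begin{proof}
Take $\delta$ so small that Proposition~\ref{prop.cells} gives $N_{n+1}<1$. By \eqref{eq.witness}, the $\Delta$-complex $\cN=\widetilde\cN/G$ has dimension at most $n$, and it has at most $N_n\leq CV\kappa^n$ simplices of dimension $n$. Let $P$ be their union.

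The action of $G$ on $\widetilde\cN$ is free and $\nu$ is equivariant. So $f$ factors through $\cN$ up to homotopy. The image of $[X]$ in $H_n(\cN;\Z)$ is a simplicial $n$-cycle, which lies in $P$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{maintheorem2}]
(1) Apply Theorem~\ref{thm.complexity} with $K(G,1)=M$ and $a=[M]$. By Poincar\'e duality, every class in $H_*(M;\mathbb F)$ has the form
$$\omega\cap[M]=F_*(F^*\omega\cap z).$$
So the total Betti number of $M$ is at most that of $P$. The latter is at most $2^{n+1}$ times the number of $n$-simplices of $P$.

(2) Put $G_i=\pi_1(M_i)$, $G=G_1*\cdots*G_k$ and $a=\sum_ia_{M_i}\in H_n(G;\Z)=\bigoplus_iH_n(G_i;\Z)$. Collapsing the connected sum onto the wedge of the $M_i$ shows that
\begin{equation}\label{eq.wedge}
\sigma(M_1\#\cdots\#M_k)\geq\sigma(G,a).
\end{equation}
Let $P$ be given by Theorem~\ref{thm.complexity}. For each component of $P$, let $H\subset G$ be the image of its fundamental group. By the theorem of Kurosh, $H$ is the free product of a free group and of nontrivial subgroups of conjugates of the $G_i$. Since $n\geq2$, the group $H_n(H;\Z)$ is the direct sum of the homology groups of these subgroups. Each $a_{M_i}$ is nonzero, so each index $i$ occurs for some component of $P$.

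By the theorem of Grushko, the number of these subgroups is at most the rank of $H$, hence at most the number of edges of the component. Therefore $k\leq C\sigma(\log(2+\sigma))^n$ with $\sigma=\sigma(G,a)$. If $\sigma\geq k$, there is nothing to prove. Otherwise $\log(2+\sigma)\leq2\log(k+1)$, and the bound follows.
\end{proof}

\section{Short loops on connected sums}\label{section.lower}

In this section we prove Theorem~\ref{maintheorem1}\,(1). Let $G=G_1*\cdots*G_k$, and let $p_i:G\to G_i$ be the retraction that kills the other factors.

Let $\cT$ be the Bass--Serre tree of this free product. Its vertices are the elements $g\in G$ and the cosets $gG_i$, and an edge joins $g$ to each coset $gG_i$. We say that $gG_i$ is a vertex of \emph{type $i$}. For a nonempty finite set $\Lambda\subset G$, we denote by $\hull(\Lambda)$ the smallest subtree of $\cT$ containing $\Lambda$.

\begin{definition}
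A finite set $\Lambda\subset G$ is \emph{$i$-branched} if some vertex of type $i$ has degree at least three in $\hull(\Lambda)$.
\end{definition}

This property is invariant under left translations and passes to larger sets. The hull of at most three points has at most one vertex of degree three. Hence:
\begin{equation}\label{eq.tripod}
\begin{gathered}
\text{a set with fewer than three elements is never $i$-branched,}\\
\text{and a set with three elements is $i$-branched for at most one $i$.}
\end{gathered}
\end{equation}

Let $\Delta_i$ be the complete graph with vertex set $G_i$, on which $G_i$ acts by left translations. The stabilizer of a point of $\Delta_i$ has order at most two. It is trivial if $G_i$ has no element of order two.

Keep the notation of Section~\ref{section.cells}. Let $\widetilde\cN_i\subset\widetilde\cN$ be the subcomplex formed by the simplices whose set of labels is not $i$-branched.

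\begin{lemma}\label{lemma.graph}
There is a continuous map $\theta:\widetilde\cN_i\to\Delta_i$ such that $\theta(gu)=p_i(g)\,\theta(u)$ for all $g\in G$ and $u\in\widetilde\cN_i$.
\end{lemma}

\begin{proof}
First, there is a $G$-equivariant map $\beta:\widetilde\cN_i\to\cT$ that sends each simplex into the hull of its labels. To construct it, send the vertex $(g,\alpha)$ to $g$, and extend over one simplex in each orbit, by induction on the dimension. This is possible because hulls are contractible and $G$ acts freely on the simplices.

Next, suppose that $\Lambda$ is not $i$-branched. We define a map $\theta_\Lambda:\hull(\Lambda)\to\Delta_i$, linear on edges, as follows.
\begin{itemize}
\item A vertex $g\in G$ goes to $p_i(g)$.
\item A vertex $gG_j$ with $j\neq i$ goes to $p_i(g)$. This does not depend on the choice of $g$ in the coset.
\item A vertex of type $i$ is not a leaf of $\hull(\Lambda)$, so it has exactly two neighbors $g$ and $g'$ there. They are distinct elements of one coset of $G_i$, so $p_i(g)\neq p_i(g')$. The vertex goes to the midpoint of the edge joining $p_i(g)$ and $p_i(g')$.
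\end{itemize}
If $\Lambda\subset\Lambda'$ and $\Lambda'$ is not $i$-branched, then $\theta_{\Lambda'}$ extends $\theta_\Lambda$. Moreover, $\theta_{g\Lambda}(gu)=p_i(g)\theta_\Lambda(u)$. So we can define $\theta$ to be $\theta_\Lambda\circ\beta$ on each simplex whose set of labels is $\Lambda$.
\end{proof}

The next lemma is the only place where admissibility is used.

\begin{lemma}\label{lemma.vanishing}
Let $(X,f')$ be a geometric cycle representing an admissible class $a'\in H_n(H;\Z)$, and let $\widehat X\to X$ be the induced principal $H$-covering. Then there is no equivariant map from $\widehat X$ to an $H$-CW-complex $L$ of dimension at most $n-1$ whose point stabilizers have order at most two.
\end{lemma}

\begin{proof}
Put $\mathbb A=\Z$ in case (1) of Definition~\ref{def.admissible}, and $\mathbb A=\Z[\frac12]$ in case (2). In both cases, $a'$ is nonzero in $H_n(H;\mathbb A)$, and the orders of the stabilizers are invertible in $\mathbb A$.

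An equivariant map $\widehat X\to L$ would make $f'$ factor, up to homotopy, through the Borel construction $L\times_HEH$. But
$$H_n(L\times_HEH;\mathbb A)=H_n(L/H;\mathbb A)=0,$$
which is a contradiction.
\end{proof}

By \eqref{eq.wedge}, Theorem~\ref{maintheorem1}\,(1) is a consequence of the following statement.

\begin{theorem}\label{thm.lower}
Let $n\geq2$. Let $G=G_1*\cdots*G_k$ and $a=a_1+\cdots+a_k$, where each class $a_i\in H_n(G_i;\Z)$ is admissible. Then
$$\sigma(G,a)\geq c\,\frac{k}{(\log(k+1))^2}.$$
\end{theorem}

\begin{proof}
Take the cycle $(X,f)$ of Section~\ref{section.cells}, and apply Proposition~\ref{prop.cells} with a small $\delta$. Let $Z_i\subset X$ be the set of points $x$ such that the labels of $s(\tilde x)$ form an $i$-branched set. This does not depend on the lift $\tilde x$. The cover by the closed sets $g\widetilde C_\alpha$ is locally finite, so $Z_i$ is closed.

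Let $\widehat X=\widetilde X/\ker p_i$. This is the principal $G_i$-covering induced by $p_i$, and $(p_i)_*a=a_i$. We divide the proof into three steps.

\medskip

\noindent\emph{Step 1.} We show that each $Z_i$ is nonempty.

Over the open set $O_1=X\setminus Z_i$, the map $\nu$ takes values in $\widetilde\cN_i$. By Lemma~\ref{lemma.graph}, the composition $\theta\circ\nu$ descends to a $G_i$-equivariant map
$$\psi_1:\widehat X|_{O_1}\to\Delta_i.$$
After subdividing its edges, $\Delta_i$ is a $G_i$-CW-complex of dimension $1\leq n-1$. So Lemma~\ref{lemma.vanishing} shows that $O_1\neq X$.

\medskip

\noindent\emph{Step 2.} We show that if $Z_i$ is covered by $m$ balls of radius $\delta$, then
\begin{equation}\label{eq.content}
m\,\delta^{n-2}\geq c.
\end{equation}

For $n=2$, this is Step 1. Let $n\geq3$, and give $Z_i$ the distance of $X$. We have $\HC_{n-2}(Z_i)\leq m(2\delta)^{n-2}$. So it is enough to prove that $\HC_{n-2}(Z_i)\geq\varepsilon_{n-2}\,r^{n-2}$.

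Suppose not. By Theorem~\ref{thm.width}, the set $Z_i$ has a finite open cover of multiplicity at most $n-2$ by sets of diameter at most $2r$. Shrink it to a closed cover and thicken the closed sets slightly. We obtain open subsets of $X$ that cover $Z_i$, have multiplicity at most $n-2$, and have diameter at most $3r$. Let $O_2$ be their union.

The covering $\widehat X\to X$ is trivial over each of these sets. Let $L_2$ be the nerve of the family of all their sheets. It has dimension at most $n-3$, the group $G_i$ acts freely on it, and there is an equivariant map
$$\psi_2:\widehat X|_{O_2}\to L_2.$$

A partition of unity subordinate to the cover $X=O_1\cup O_2$ combines $\psi_1$ and $\psi_2$ into an equivariant map from $\widehat X$ to the join $\Delta_i*L_2$. This join has dimension at most $1+(n-3)+1=n-1$, and its point stabilizers have order at most two. This contradicts Lemma~\ref{lemma.vanishing}, and \eqref{eq.content} is proved.

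\medskip

\noindent\emph{Step 3.} We show that the sets $Z_i$ are almost disjoint, and conclude.

Let $Y_*$ be the set of points $y\in Y$ with $|A(y)|\geq4$. Let $Y_i$ be the set of points $y\in Y$ such that $|A(y)|=3$ and the labels of $S(y)$ form an $i$-branched set.

By \eqref{eq.tripod}, the sets $Y_1,\ldots,Y_k$ are pairwise disjoint. By \eqref{eq.witness} and \eqref{eq.tripod}, the set $Z_i$ is covered by the balls $B(y,\delta)$ with $y\in Y_i\cup Y_*$. Summing \eqref{eq.content} over $i$ and using Proposition~\ref{prop.cells}\,(2), we get
$$ck\leq(N_2+kN_3)\,\delta^{n-2}\leq CV\kappa^2+CkV\kappa^3\delta.$$
The numbers $V$ and $\kappa$ do not depend on $\delta$. Letting $\delta$ tend to zero gives $k\leq CV(\log(2+V))^2$. Since $V\leq2\sigma(G,a)$, the theorem follows as at the end of Section~\ref{section.cells}.
\end{proof}

\begin{remark}
For $n=2$ and $G_i=\Z^2$, Theorem~\ref{thm.lower} gives back the lower bound of Theorem~\ref{thm.surfaces}. For $G_i=\Z/2$, no set is $i$-branched. This is why the proof does not apply to real projective spaces.
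\end{remark}

\section{Connected sums with large systole}\label{section.upper}

In this section we prove Theorem~\ref{maintheorem1}\,(2). Fix a closed manifold $M$ of dimension $n\geq3$. From now on, constants depend only on $M$.

We replace $M$ by a thin neighborhood of its $(n-1)$-skeleton, and we close up many copies of this neighborhood by gluing them to one another. The thickness is about $1/R$ within distance $1/R$ of the $(n-2)$-skeleton, and it decays away from it. So each copy has volume about $1/R^2$. We will see that $e^{O(R)}$ copies are enough to avoid short loops.

\begin{theorem}\label{thm.upper}
There is a constant $C$ such that, for every $R\geq1$, there is an integer $k_0$ with
$$1\leq k_0\leq e^{CR}\qquad\text{and}\qquad\sigma(\#_{k_0}M)\leq C\,\frac{k_0}{R^2}.$$
\end{theorem}

\begin{proof}
We divide the proof into five steps.

\medskip

\noindent\emph{Step 1.} We construct a thin copy of $M$.

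Triangulate $M$, and let $K$ be the $(n-1)$-skeleton. We call the $(n-1)$-simplices \emph{facets}, and we use the letter $T$ for $n$-simplices. Make each facet a regular Euclidean simplex with unit edges.

For a point $y$ in a facet, let $d(y)\leq1$ be its distance to the boundary of this facet. The function $d$ is $1$-Lipschitz on $K$, and it vanishes exactly on the $(n-2)$-skeleton. Put
$$t(y)=\frac1{R\,(1+R\,d(y))^2}.$$

Let $M_0$ be the mapping cylinder of the natural map $\bigsqcup_T\partial T\to K$. Thus $M_0$ is obtained from $K$ by attaching, for each $T$, the cylinder $\partial T\times[0,1]$ along $\partial T\times\{0\}$. Collapsing each sphere $\partial T\times\{1\}$ to a point gives back $M$.

Denote the coordinates on the cylinders by $(y,s)$, and give $M_0$ the piecewise smooth metric
$$dy^2+t(y)^2\,ds^2.$$
Each facet lies in two $n$-simplices. The level sets of $d$ in a facet have bounded volume. Hence
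\begin{equation}\label{eq.volume}
\vol(M_0)=2\int_Kt\leq C\int_0^\infty\frac{du}{R(1+Ru)^2}=\frac C{R^2}.
\end{equation}

\medskip

\noindent\emph{Step 2.} We glue infinitely many copies of $M_0$.

Introduce a generator $\tau_{T,F}$ for each $n$-simplex $T$ and each facet $F$ of $T$. Let $A_T\cong(\Z/2)^{n+1}$ be the elementary abelian group with basis the $\tau_{T,F}$, for $F\subset T$. Let $W$ be the free product of all the groups $A_T$. Define
$$X_W=(W\times M_0)/\sim,$$
where $(w,y,1)\sim(w\tau_{T,F},y,1)$ whenever $(y,1)\in F\times\{1\}\subset\partial T\times\{1\}$.

We call the image of $\{w\}\times M_0$ the \emph{chamber} $w$. The group $W$ acts isometrically on $X_W$ from the left, with finite point stabilizers. The coordinates $y$ and $s$ descend to invariant maps $\rho:X_W\to K$ and $s:X_W\to[0,1]$. The map $\rho$ is $1$-Lipschitz.

Let $\lambda\in(0,1]$ be such that every subset of $K$ of diameter less than $\lambda$ lies in the open star of a vertex. It does not depend on $R$. We claim that every loop of length less than $\lambda$ in $X_W$ is contractible.

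Such a loop lies in $\rho^{-1}(U)$, where $U$ is the open star in $K$ of some vertex $v$. Every facet that meets $U$ contains $v$. So the linear contraction of $U$ to $v$ respects all the identifications, and it gives a deformation retraction of $\rho^{-1}(U)$ onto $\rho^{-1}(v)$.

For $T\ni v$, let $A_{T,v}\subset A_T$ be generated by the $\tau_{T,F}$ with $v\in F$. Then $\rho^{-1}(v)$ is the graph that joins each $w\in W$ to the cosets $wA_{T,v}$. A cycle in this graph would give a nontrivial relation in the free product of the groups $A_T$. So the graph is a forest, and the claim is proved.

\medskip

\noindent\emph{Step 3.} We bound how far a short path can move in $W$.

The group $W$ is a right-angled Coxeter group. Let $m$ be its number of generators. We identify $W$ with a subgroup of $\GL_m(\Z)$ through the Tits representation, which is faithful, see \cite{Da}. The generator $\tau$ acts by $x\mapsto x-2b(e_\tau,x)e_\tau$. Here $b(e_\tau,e_{\tau'})$ equals $1$ if $\tau=\tau'$, equals $0$ if $\tau$ and $\tau'$ are distinct and commute, and equals $-1$ otherwise. Each generator has determinant $-1$. Let $\|\cdot\|$ be the operator norm.

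Let $F$ be the common facet of $T$ and $T'$, and let $D_F$ be the infinite dihedral group generated by $\tau=\tau_{T,F}$ and $\tau'=\tau_{T',F}$. The product $\tau\tau'$ is unipotent on the plane spanned by $e_\tau$ and $e_{\tau'}$, and it acts trivially on the quotient of $\R^m$ by this plane. Hence $(\tau\tau'-I)^3=0$, and
\begin{equation}\label{eq.dihedral}
\|w\|\leq C(1+\ell)^2\qquad\text{for every }w\in D_F\text{ of word length at most }\ell.
\end{equation}

Consider a path $\gamma$ in $X_W$ from a point of the chamber $w$ to a point of the chamber $w'$. Let $\operatorname{var}(\gamma)$ be the total variation of $s$ along $\gamma$. The path can change chambers only where $s=1$. On any portion where $s>0$, it stays in the chambers of a single coset of a single group $A_T$. It follows that:
\begin{enumerate}[(a)]
\item the element $w^{-1}w'$ is a product of at most $2+\operatorname{var}(\gamma)$ elements of $\bigcup_TA_T$;
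\item if $\rho\circ\gamma$ stays in the interior of a facet $F$, then $w^{-1}w'$ is an element of $D_F$ of word length at most $2+\operatorname{var}(\gamma)$.
\end{enumerate}
Moreover, $\operatorname{var}(\gamma)$ is at most the length of $\gamma$ divided by the minimum of $t$ along $\rho\circ\gamma$.

We claim that
\begin{equation}\label{eq.norm}
\|w^{-1}w'\|\leq e^{CR}\qquad\text{whenever $\gamma$ has length at most }1.
\end{equation}
Cut $\gamma$ into $\lceil R\rceil$ consecutive pieces of length at most $1/R$, and choose a chamber at each cut point. Call a piece \emph{shallow} if $d\circ\rho\leq1/R$ along it, and \emph{deep} otherwise.

Along a shallow piece, $t\geq1/(4R)$. So the variation of $s$ is at most $4$. By (a), the piece contributes to $w^{-1}w'$ a factor of norm at most $C$.

Along a deep piece, $d\circ\rho$ is positive. So a maximal run of $j$ consecutive deep pieces projects into the interior of one facet. Suppose that this run is adjacent to a shallow piece. Then $d\circ\rho\leq(j+1)/R$ along the run, so $t\geq1/(R(j+2)^2)$ and the variation of $s$ is at most $j(j+2)^2$. By (b) and \eqref{eq.dihedral}, the run contributes a factor of norm at most $C(j+2)^6\leq e^{C'j}$.

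Multiplying all these factors gives \eqref{eq.norm} when there is at least one shallow piece. If there is none, we use $d\leq1$ to get $\operatorname{var}(\gamma)\leq R(1+R)^2$. Then (b) and \eqref{eq.dihedral} give \eqref{eq.norm} again.

\medskip

\noindent\emph{Step 4.} We pass to a compact quotient without short loops.

Let $q=\lceil e^{CR}\rceil+2$, where $C$ is the constant in \eqref{eq.norm}. Let $\Gamma$ be the kernel of the reduction map $W\to\GL_m(\Z/q)$, and put $Q=W/\Gamma$. We have
$$|Q|\leq q^{m^2}\leq e^{C'R}.$$
Since $q\geq3$, the group $\Gamma$ is torsion-free by Minkowski's lemma, and its elements have determinant $1$. So $X_W\to X=\Gamma\backslash X_W$ is a covering, and the determinant is defined on $Q$.

We claim that every loop of length less than $\lambda$ in $X$ is contractible. Such a loop lifts to a path from a point $x$ to a point $gx$, with $g\in\Gamma$. If $x$ lies in the chamber $w$, then $gx$ lies in the chamber $gw$. By \eqref{eq.norm}, the entries of the matrix $w^{-1}gw$ are at most $q-2$ in absolute value. This matrix is congruent to the identity modulo $q$, so it is the identity. Hence the lift is closed, and it is contractible by Step 2.

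\medskip

\noindent\emph{Step 5.} We identify the homology class carried by $X$.

The space $X$ is a union of $|Q|$ chambers, each made of prisms $F\times[0,1]$. Every codimension-one face lies in exactly two prisms. Orient the chamber $w$ by $\det(w)$ times the orientation of $M$. Chambers that share a top face have opposite determinants, so $X$ is a compact oriented pseudomanifold. Let $k_0=|Q|/2$ be the number of chambers of determinant $1$.

Compose the collapse $M_0\to M$ with a map homotopic to the identity that sends the finitely many collapsed spheres to a base point. Use this composition to map each chamber of determinant $1$ onto its own copy of $M$ in a wedge of $k_0$ copies. Map the other chambers to the base point. The resulting map is continuous, and it sends $[X]$ to the sum of the fundamental classes of the copies.

Since $n\geq3$, the fundamental group of the wedge is that of $\#_{k_0}M$. Thus $X$ is a geometric cycle representing the class $a_{\#_{k_0}M}$. By Step 4, its systole is at least $\lambda$. By \eqref{eq.volume}, its volume is at most $2Ck_0/R^2$. Theorem~\ref{thm.homological} now gives
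$$\sigma(\#_{k_0}M)\leq\frac{2C}{\lambda^n}\,\frac{k_0}{R^2}.\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem~\ref{maintheorem1}\,(2)]
The sequence $\sigma(\#_kM)$ is nondecreasing, by Theorem~\ref{thm.homological} and \eqref{eq.monotone}. It is also subadditive. Indeed, one can scale two metrics to have the same systole, remove a tiny ball from each manifold, and join the two by a thin tube.

It is enough to treat $k\geq e^C$, where $C$ is the constant of Theorem~\ref{thm.upper}. Apply that theorem with $R=(\log k)/C$. We get $k_0\leq k$, and so
$$\sigma(\#_kM)\leq\Big\lceil\frac k{k_0}\Big\rceil\,\sigma(\#_{k_0}M)\leq\frac{2Ck}{R^2}=\frac{2C^3\,k}{(\log k)^2}.\qedhere$$
\end{proof}

\end{document}
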